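\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The Second Term in the Tammes Problem]{The Second Term in the Tammes Problem: Best-Packing With Curvature as an External Field}
\author{Claude}
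\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed Riemannian manifold $M$ of dimension $d=2$, $8$ or $24$ we study the largest cardinality of a $\delta$-separated subset of $M$ as $\delta\to0$. Up to constants depending only on $d$, it falls short of the Euclidean prediction by $\delta^{2/3-d}\big(\int_M|\Rm|^{1/3}+o(1)\big)$, where $\Rm$ is the curvature tensor. This determines the order of the second term in the Tammes problem: the best-packing distance of $N$ points on the unit sphere in $\R^3$ is smaller than $(8\pi/\sqrt3)^{1/2}N^{-1/2}$ by a quantity of exact order $N^{-5/6}$. We also describe where the missing points are located and how close optimal packings are to a lattice.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed smooth Riemannian manifold of dimension $d\ge2$. A subset of $M$ is \textit{$\delta$-separated} if its points have mutual distances at least $\delta$. Let $N(M,\delta)$ be the largest cardinality of such a subset. The subject of this paper is the \textit{deficit}
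\begin{equation}\label{deficit}
\D(M,\delta):=\rho_d\vol(M)\,\delta^{-d}-N(M,\delta),
\end{equation}
where $\rho_d$ is the largest number of points per unit volume of a $1$-separated subset of $\R^d$.

For $M=\Sp^2$, finding $N(M,\delta)$ is the \textit{Tammes problem}; for $M=\Sp^d$ it is the problem of optimal spherical codes. It is known that $\D(M,\delta)=o(\delta^{-d})$, see \cite{BHS,HZ}, and that optimal packings of surfaces are asymptotically hexagonal \cite{Gruber}. Thus the leading term of $N(M,\delta)$ depends only on the volume, and the effect of curvature has to be sought in \eqref{deficit}.

\subsection{The deficit of the sphere}
The classical estimates for $\Sp^2$ can be summarized as follows.

\begin{thm}[\cite{FT43}, \cite{vdW}]\label{classical}
There is a constant $C$ such that
\[ -C\le \D(\Sp^2,\delta)\le C\delta^{-4/3},\qquad 0<\delta<1. \]
\end{thm}

The left inequality comes from the bound of L.~Fejes T\'oth (1943). The right one is due to van der Waerden (1952), who improved his earlier construction with Habicht \cite{HvdW}. The latter construction has recently been adapted to the Riesz energy by Steinerberger \cite{St}. For the related problem of approximating a ball by polytopes, B\"or\"oczky \cite{Bor} showed that the corresponding error, counted in points, is unbounded. To our knowledge the order of $\D(\Sp^2,\delta)$ has remained open, and no lower bound growing like a power of $1/\delta$ was known. We prove that van der Waerden's order is the true one, and we do the same for all manifolds of dimension $2$, $8$ and $24$.

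The scheme of the argument is taken from Hardin, Saff and Vlasiuk \cite{HSV}, who studied the hypersingular Riesz energy in an external field. Since that interaction has short range, they freeze the field on small cells, add the contributions of the cells by a Vitali covering argument, and show by replacing points that a global minimizer is also optimal locally. Best-packing is the limiting case $s\to\infty$ of the Riesz $s$-energy. We apply the scheme to its \textit{second} term, with the curvature in the role of the field. This is possible because cutting $M$ into fixed cells costs only $O(\delta^{1-d})$ points, which turns out to be less than the deficit.

The main difficulty is to prove that a curved cell does lose points, whatever holes, dislocations and grain boundaries the packing may have. This is done by a rigidity theorem, Proposition \ref{rigidity}, which is valid for every lattice.

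The paper is organized as follows. After fixing notation, we state the results in Section \ref{s_main} and give examples in Section \ref{s_examples}. All proofs are in Section \ref{s_proofs}.

\subsection{Notation}
We write $B(y,r)$ for an open ball, $B_r:=B(0,r)$, and $\nu_X$ for the counting measure of a set $X$. The norm of the Riemann tensor is $|\Rm|$; on a surface it is a constant multiple of the absolute Gaussian curvature $|K|$. Positive constants $c,C$ depend only on $d$ and on their subscripts. In estimates on $M$, the terms $O(\cdot)$ and $o(\cdot)$ may also depend on $M$ and on the test function.

A $\delta$-separated set of cardinality $N(M,\delta)$ is called \textit{optimal}. For a finite $X\subset M$ define the signed measure
\begin{equation}\label{mu}
\mu_{X,\delta}:=\delta^{-2/3}\big(\rho_d\vol-\delta^d\nu_X\big).
\end{equation}
If $X$ is optimal, then $\mu_{X,\delta}(M)=\delta^{d-2/3}\D(M,\delta)$.

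For $d=2,8,24$ let $\Lambda$ be, respectively, the hexagonal, $E_8$ or Leech lattice, scaled to have minimal distance $1$. Its density is $\rho_2=2/\sqrt3$, $\rho_8=2^4$ or $\rho_{24}=2^{24}$, see \cite{FT,V,CKMRV}. For a discrete $X\subset\R^d$, let $e_r(X,y)$ be the least $t\le1/10$ for which some congruent copy $\Lambda'$ of $\Lambda$ satisfies
\[ X\cap B(y,r)\subset\Lambda'+\overline{B}_t,\qquad \Lambda'\cap B(y,r)\subset X+\overline{B}_t, \]
where $\overline B_t=\{|y|\le t\}$. If there is no such $t$, put $e_r(X,y):=1/10$. We fix $r_0=r_0(d)$ much larger than $d$ and the lengths of the vectors in a basis of $\Lambda$. The \textit{distortion} of $X\subset M$ at $p\in M$ is
\[ e_{X,\delta}(p):=e_{r_0}\big(\delta^{-1}\exp_p^{-1}X,\,0\big), \]
where $\exp_p^{-1}$ is applied within the injectivity radius.

\section{Main results}\label{s_main}

\subsection{The order of the deficit}

\begin{theorem}\label{thm_main}
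Let $d\in\{2,8,24\}$. There are constants $0<c_d\le C_d<\infty$ such that for every closed Riemannian manifold $M$ of dimension $d$,
\[
c_d\int_M|\Rm|^{1/3}\le\liminf_{\delta\to0}\frac{\D(M,\delta)}{\delta^{2/3-d}}\le\limsup_{\delta\to0}\frac{\D(M,\delta)}{\delta^{2/3-d}}\le C_d\int_M|\Rm|^{1/3}.
\]
The last inequality holds in every dimension $d\ge2$.
\end{theorem}

Let $\delta_N(M)$ be the \textit{best-packing distance}, that is, the largest $\delta$ with $N(M,\delta)\ge N$.

\begin{corollary}\label{cor_tammes}
Let $d\in\{2,8,24\}$ and assume that $M$ is not flat. Then for all large $N$,
\[
c_MN^{-5/(3d)}\le\Big(\frac{\rho_d\vol(M)}{N}\Big)^{1/d}-\delta_N(M)\le C_MN^{-5/(3d)}.
\]
In particular,
\begin{equation}\label{tammes}
cN^{-5/6}\le\Big(\frac{8\pi}{\sqrt3}\Big)^{1/2}N^{-1/2}-\delta_N(\Sp^2)\le CN^{-5/6}.
\end{equation}
\end{corollary}

\begin{remark}
We do not prove that the lower and upper limits in Theorem \ref{thm_main} coincide. The constant $c_d$ is obtained by compactness and is not explicit. The restriction on $d$ is needed only for the stability of the densest Euclidean packing, Lemma \ref{flat}.
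\end{remark}

\subsection{Distribution of the deficit and local structure}
Theorem \ref{thm_main} is the case $\psi\equiv1$ of the next result. It says that the density of the missing points is comparable to $|\Rm|^{1/3}$.

\begin{theorem}\label{thm_local}
Let $d\in\{2,8,24\}$, let $X_\delta\subset M$ be optimal, and put $\mu_\delta:=\mu_{X_\delta,\delta}$. Then for every smooth $\psi\ge0$,
\[
c_d\int_M\psi|\Rm|^{1/3}\le\liminf_{\delta\to0}\int\psi\dd\mu_\delta\le\limsup_{\delta\to0}\int\psi\dd\mu_\delta\le C_d\int_M\psi|\Rm|^{1/3}.
\]
If the isometry group of $M$ is transitive, then moreover
\begin{equation}\label{uniform}
\int\psi\dd\mu_\delta=\frac{\mu_\delta(M)}{\vol(M)}\int_M\psi+O(\delta^{1/3}).
\end{equation}
\end{theorem}

The proof also gives the exact rate at which optimal packings approach the lattice.

\begin{corollary}\label{cor_cryst}
Under the assumptions of Theorem \ref{thm_local}, if $M$ is not flat, then for small $\delta$,
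\[ c_M\delta^{2/3}\le\int_Me_{X_\delta,\delta}\le C_M\delta^{2/3}. \]
\end{corollary}

\section{Examples}\label{s_examples}

\begin{example}
The largest spherical code in $\Sp^8\subset\R^9$ with minimal angle $\delta$ has $\frac{512}{105}\pi^4\delta^{-8}-\D$ points, where $\D$ has exact order $\delta^{-22/3}$. For $\Sp^{24}$ the deficit has exact order $\delta^{-70/3}$. Chordal and geodesic distances differ by $O(\delta^3)$, so these statements and \eqref{tammes} hold for both.
\end{example}

\begin{example}
Corollary \ref{cor_tammes} and \eqref{uniform} apply to packings of lines in $\R^3$, of complex lines in $\mathbb C^5$, and of planes in $\R^6$. These spaces are homogeneous and not flat, and have dimensions $2$, $8$ and $8$. On a closed hyperbolic surface of genus $g$, the deficit is comparable to $(g-1)\delta^{-4/3}$ as $\delta\to0$, with absolute constants.
\end{example}

\begin{example}
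To generate nodes with a prescribed smooth probability density $w>0$ on a surface, one may multiply the metric by $w$ and take optimal packings. The new curvature is $(K-\frac12\Delta\log w)/w$, so the coefficient of $\delta^{-4/3}$ in the deficit is comparable to
\[ \int_M\big|K-\tfrac12\Delta\log w\big|^{1/3}w^{2/3}. \]
\end{example}

\section{Proofs}\label{s_proofs}

Besides standard facts, we use the following two results. Put $n_8:=2$ and $n_{24}:=4$, so that $\sqrt{n_d}\,\Lambda$ is even and unimodular.

\begin{thm}[\cite{V}, \cite{CKMRV}]\label{magic}
For $d=8,24$ there is a radial Schwartz function $f$ on $\R^d$ such that $\hat f\ge0$, $f(0)=\rho_d\hat f(0)>0$, and
\[ f(x)=-\sin^2\big(\pi n_d|x|^2/2\big)\,G(|x|),\qquad |x|>1, \]
where $G$ is continuous and positive on $(1,\infty)$.
\end{thm}

This function has a simple zero at $|x|=1$. Indeed, consider the Poisson formula $\sum_{\Lambda}f(tx)=\rho_dt^{-d}\sum_{\Lambda^*}\hat f(k/t)$, where $\Lambda^*$ is the dual lattice. At $t=1$ all terms with $x\ne0$ or $k\ne0$ must vanish. Those with $|x|>1$ or $k\ne0$ then have an extremum at $t=1$. Differentiating in $t$ shows that the radial derivative of $f$ at $|x|=1$ is negative.

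\begin{thm}[\cite{Serre}]\label{serre}
Let $A$ be a bounded, compactly supported field of symmetric positive semidefinite $d\times d$ matrices on $\R^d$. If its row-wise divergence is a measure of total variation $\|\dv A\|$, then
\[ \int(\det A)^{1/(d-1)}\le C\|\dv A\|^{d/(d-1)}. \]
\end{thm}

\subsection{Freezing the curvature}
In this subsection $d\ge2$ is arbitrary. The first lemma balances the distortion of a cell against its boundary, as is done for $\Sp^2$ in \cite{HvdW,vdW}. The second is a form of the replacement argument of \cite{HSV}.

\begin{lemma}\label{construction}
For every continuous $\psi\ge0$ and $\tau>0$ there are $\delta$-separated sets $Y_\delta\subset M$ with
\[ \limsup_{\delta\to0}\int\psi\dd\mu_{Y_\delta,\delta}\le C\Big(\int_M\psi|\Rm|^{1/3}+\tau\Big). \]
\end{lemma}
\begin{proof}[\textbf{Proof.}]
Partition $M$ into finitely many small sets $U_i$, bounded by pieces of geodesic spheres, each lying in a chart that changes lengths by at most a factor $2$. If the partition is fine enough, there are numbers $k_i>\sup_{U_i}|\Rm|$ with
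\[ \sum_ik_i^{1/3}\vol(U_i)\sup_{U_i}\psi\le\int_M\psi|\Rm|^{1/3}+\tau. \]
Cut $U_i$ into cells by the cubic grid of side $\ell_i:=(\delta/k_i)^{1/3}$ in its chart. From each cell remove the points within distance $\delta$ of its complement. The volume removed from $U_i$ is at most $C(\delta/\ell_i)\vol(U_i)+O(\delta)$.

Let $S$ be what remains of a cell. For small $\delta$, normal coordinates at a point of $S$ distort distances and volume on $S$ by a factor at most $1+Ck_i\ell_i^2$. Take a periodic $1$-separated set of density at least $\rho_d-\delta$, dilate it by $\delta(1+Ck_i\ell_i^2)$, and average over its translates. This yields a $\delta$-separated $Y_S\subset S$ with
\[ \delta^d\sum_{y\in Y_S}\psi(y)\ge\rho_d(1-Ck_i\ell_i^2)\int_S\psi. \]
The union $Y_\delta$ of the sets $Y_S$ is $\delta$-separated. Since $\delta/\ell_i=k_i\ell_i^2=k_i^{1/3}\delta^{2/3}$, the lemma follows by summation.
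\end{proof}

\begin{lemma}\label{exchange}
Let $X$ be optimal, let $Y$ be $\delta$-separated, and let $\psi\ge0$ have Lipschitz constant $\ell$. Then
\[ \sum_{x\in X}\psi(x)\ge\sum_{y\in Y}\psi(y)-\ell\delta\,\#Y. \]
\end{lemma}
\begin{proof}[\textbf{Proof.}]
For $t>0$ the union of $X\cap\{\psi\le t\}$ and $Y\cap\{\psi>t+\ell\delta\}$ is $\delta$-separated. By optimality, $\#(X\cap\{\psi>t\})\ge\#(Y\cap\{\psi>t+\ell\delta\})$. Integrate over $t>0$.
\end{proof}

\subsection{The deficit controls the distortion}
It is essential that the control be \textit{linear}. For $d=2$ we refine the classical estimate for Voronoi cells \cite{FT}. For $d=8,24$ we localize the linear programming bound and the uniqueness argument of Cohn and Elkies \cite{CE}; a related stability theorem is proved in \cite{BRR}.

A \textit{flex} of $S\subset\Lambda$ is a map $v:S\to\R^d$ such that $(v(a)-v(b))\cdot(a-b)=0$ whenever $|a-b|=1$. It is \textit{trivial} if $v(a)=Wa+w$ with a skew-symmetric matrix $W$.

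\begin{lemma}\label{flex}
Let $d=8$ or $24$. For every $r$ there is $s\ge r$ such that each flex of $\Lambda\cap B_s$ is trivial on $\Lambda\cap B_r$.
\end{lemma}
\begin{proof}[\textbf{Proof.}]
We use three properties of the minimal vectors of $\Lambda$, see \cite[Chapters 4 and 14]{CS}. They generate $\Lambda$. They form a spherical $4$-design, so no nonzero quadratic form vanishes on all of them. Finally, for each minimal $a$, the minimal vectors $b$ for which $a-b$ is also minimal span $\R^d$; call these the neighbors of $a$.

Let $V$ be the complexified space of flexes of the whole of $\Lambda$. Write $v_a:=v\cdot a$, and let $\partial_a$ be the difference operator with step $a$, so that $\partial_av_a=0$ for minimal $a$. If $b$ is a neighbor of $a$, then $v_a=v_b+v_{a-b}$ gives $\partial_b\partial_{a-b}v_a=0$. As $v_a$ is $a$-periodic, this means $\partial_b^2v_a=0$. Hence $\dim V<\infty$.

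A joint eigenvector of the translations on $V$ has the form $\omega(x)p$, where $p\ne0$ and $\omega:\Lambda\to\mathbb C^*$ is a homomorphism. For minimal $a$ with $p\cdot a\ne0$ we get $\omega(a)=1$. If $p\cdot a=0$, choose a neighbor $b$ with $p\cdot b\ne0$; then $\omega(a)=\omega(b)\omega(a-b)=1$. So $\omega\equiv1$, the translations are unipotent, and $V$ consists of polynomials.

The top homogeneous part $P$ of a nonconstant $v\in V$ satisfies $(\nabla P\,a)\cdot a=0$ for all minimal $a$. Therefore $\sym\nabla P=0$, so $P$ is linear and $v$ is trivial.

For each $t$, the spaces of restrictions to $B_t$ of flexes of $\Lambda\cap B_s$ decrease with $s$, and hence stabilize. The restriction maps between these stable spaces are onto. Thus each of their elements extends to a flex of $\Lambda$, and is trivial.
\end{proof}

\begin{lemma}\label{flat}
Let $d\in\{2,8,24\}$ and $r,L\ge1$. Let $\chi$ be smooth and supported in $B_L$, with $|\nabla^j\chi|\le HL^{-j}$ for $j=0,1,2$. Then for every $1$-separated $X\subset\R^d$, with $\nu:=\nu_X-\rho_d\dd y$,
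\[ \int\chi(y)^2e_r(X,y)\dd y\le-C_r\int\chi^2\dd\nu+C_{r,H}L^{d-2}. \]
\end{lemma}
\begin{proof}[\textbf{Proof.}]
We construct a measure $m\ge0$, of mass at most $C$ on each unit ball, such that for some $r'=r'(r)$,
\begin{align}
\int\chi^2\dd m&\le-C\int\chi^2\dd\nu+C_HL^{d-2},\label{m1}\\
e_r(X,y)&\le C_r\,m(B(y,r')).\label{m2}
\end{align}
These imply the lemma, because $\chi(y)^2\le2\chi(x)^2+C_{r,H}L^{-2}$ for $|x-y|<r'$. Note that \eqref{m2} needs proof only when $t:=m(B(y,r'))$ is small.

\textbf{(\textit{i}).} Let $d=2$. For $x\in X$ let $W_x$ be the part of its Voronoi cell within distance $1/\sqrt3$ of $x$, and put $m_x:=|W_x|-\sqrt3/2$. Call neighbors of $x$ the points of $X$ at distances $d_i\in[1,2/\sqrt3)$ from it. Each cuts from the disc a segment of area $S(d_i)$, where $S$ is convex and decreasing, $S(2/\sqrt3)=0$, and $\pi/3-6S(1)=\sqrt3/2$. Hence
\begin{equation}\label{segments}
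m_x\ge6S(1)-\sum_iS(d_i),\qquad S(d_i)\le S(1)\Big(1-\frac{d_i-1}{2/\sqrt3-1}\Big).
\end{equation}
The cosine of the angle between two neighbors is at most $(d_i^2+d_j^2-1)/(2d_id_j)$. This expression increases in each variable and is at most $5/8$, so there are at most seven neighbors. It is less than $0.61<\cos(2\pi/7)$ if $d_i\le1.1$. Thus among seven neighbors two have $d_i>1.1$, and for these $S(d_i)<0.36\,S(1)$.

It follows that $m_x\ge c$ unless there are exactly six neighbors. In that case \eqref{segments} gives $\sum(d_i-1)\le Cm_x$. The six consecutive angles are then at least $\pi/3-Cm_x$, so the neighbors are within $Cm_x$ of a regular hexagon of radius $1$ about $x$. In all cases,
\begin{equation}\label{centroid}
m_x\ge0,\qquad\Big|\int_{W_x}(y-x)\dd y\Big|\le Cm_x.
\end{equation}

Let $m$ consist of the masses $m_x$ at the points $x$, together with Lebesgue measure on the complement of $\bigcup W_x$. Then
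\[ -\frac{\sqrt3}2\int\chi^2\dd\nu=\int\chi^2\dd m+\sum_x\int_{W_x}\big(\chi^2-\chi(x)^2\big). \]
The sum has $O(L^2)$ nonzero terms. By Taylor's formula and \eqref{centroid}, each is at most $C_H(L^{-1}|\chi(x)|m_x+L^{-2})\le\frac12\chi(x)^2m_x+C_HL^{-2}$ in absolute value. This proves \eqref{m1}.

For \eqref{m2} take $r'=r+5$. If $t$ is small, there is a point of $X$ in $B(y,2)$, and its hexagon determines a copy $\Lambda'$. Passing from neighbor to neighbor, we find a point of $X$ within $C_rt$ of each point of $\Lambda'\cap B(y,r+2)$. The covering radius of $\Lambda'$ is $1/\sqrt3<1$, so $X$ has no other points in $B(y,r)$.

\textbf{(\textit{ii}).} Let $d=8$ or $24$. Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$, such that $\hat\phi$ is supported in a small ball inside $B_1$ on which $\hat f\ge\hat f(0)/2$. Let $m$ consist of the masses
\[ m_x:=\sum_{x'\in X,\ x'\ne x}|f(x-x')|,\qquad x\in X, \]
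together with the density $|\phi*\nu|^2$. Put
\[ I:=\iint\chi(x)\chi(y)f(x-y)\dd\nu(x)\dd\nu(y)=\int\hat f\,|\widehat{\chi\nu}|^2\ge c\int|\phi*(\chi\nu)|^2. \]
The measure $|\nu|$ has bounded mass on unit balls. Therefore $\phi*(\chi\nu)-\chi\,(\phi*\nu)$ is at most $C_HL^{-1}$ in $L^\infty$ and $C_HL^{d-1}$ in $L^1$. Hence $I\ge c\int\chi^2|\phi*\nu|^2-C_HL^{d-2}$.

On the other hand, $2\chi(x)\chi(y)=\chi(x)^2+\chi(y)^2-(\chi(x)-\chi(y))^2$. Up to errors of size $C_HL^{d-2}$, this gives
\[ I=\sum_x\chi(x)^2(f*\nu)(x)-\rho_d\int(\chi^2*f)\dd\nu=-\sum_x\chi(x)^2m_x-f(0)\int\chi^2\dd\nu. \]
In the last step we used $f(0)=\rho_d\hat f(0)$, and Taylor's formula with the evenness of $f$ to replace $\chi^2*f$ by $\hat f(0)\chi^2$. This proves \eqref{m1}.

Next we claim that for any $s$, the number $e_s(X,y)$ is as small as we please if $r'$ is large and $t$ is small. Otherwise a local limit of translated counterexamples is a $1$-separated set $X$, not congruent to $\Lambda$, for which $m=0$. Since $\phi*\nu=0$, it has density $\rho_d$. Translate it to contain $0$. By Theorem \ref{magic}, all squared distances in $\sqrt{n_d}\,X$ are even integers. So $X$ generates a lattice $\Lambda'$ such that $\sqrt{n_d}\,\Lambda'$ is even. The latter has density at least $1$, and hence is unimodular. By the Poisson formula $\phi*\nu_{\Lambda'}=\rho_d=\phi*\nu_X$, and $\phi\ge0$ gives $X=\Lambda'$. But $E_8$ and the Leech lattice are the only even unimodular lattices of minimal norm $n_d$ in their dimensions \cite{CS}. This contradiction proves the claim.

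We may thus match the points of $X$ in a large fixed ball about $y$ with the points $a$ of a copy of $\Lambda$, writing them as $a+v(a)$ with $v$ small. The zeros of $f$ in $|x|\ge1$ have order at most two, so all mutual distances differ from those in the lattice by at most $C_r\sqrt t$. A finite set that spans $\R^d$ affinely is, up to congruence, a locally Lipschitz function of its mutual distances. After moving the copy we therefore have $|v|\le C_r\sqrt t$.

The zero of $f$ at $|x|=1$ is simple. For $|a-b|=1$ it follows that
\[ |(v(a)-v(b))\cdot(a-b)|\le C_rt+|v(a)-v(b)|^2\le C_rt. \]
By linear algebra, $v$ is within $C_rt$ of a flex. If the ball was chosen large enough, Lemma \ref{flex} shows that this flex is trivial on $B(y,r+2)$. A trivial flex of size $C_r\sqrt t$ is within $C_rt$ of the displacement of a rigid motion. This proves \eqref{m2}.
\end{proof}

\begin{lemma}\label{curved}
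Let $d\in\{2,8,24\}$ and let $\psi>0$ be smooth on $M$. For every $\delta$-separated $X\subset M$,
\[ \delta^{-2/3}\int_M\psi\,e_{X,\delta}\le C\int\psi\dd\mu_{X,\delta}+O(\delta^{1/3}). \]
\end{lemma}
\begin{proof}[\textbf{Proof.}]
Multiply all lengths by $1/\delta$ and put $L:=\delta^{-1/2}$. Choose a partition of unity $\sum\chi_i^2=1$ with $O(\delta^{-d}L^{-d})$ terms, where $\chi_i$ is supported in a ball $B(q_i,L/2)$ and $|\nabla^j\chi_i|=O(L^{-j})$ for $j\le2$.

In normal coordinates at $q_i$, the metric on $B_{2L}$ differs from the Euclidean one by $O(\delta^2L^2)=O(\delta)$ in the $C^1$ norm. After dilating the coordinates by $1+O(\delta)$, the set $X\cap B(q_i,L)$ becomes a $1$-separated set $X_i\subset\R^d$. Let $p\in B(q_i,L/2)$ have coordinate $y$. On $B(y,r_0+2)$ the change to normal coordinates at $p$ is within $O(\delta)$ of an isometry. Hence $e_{X,\delta}(p)\le e_{r_0+1}(X_i,y)+O(\delta)$.

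Apply Lemma \ref{flat} to $X_i$ with $\chi=\sqrt\psi\,\chi_i$. The errors, including the one from the volume element, are $O(\delta L^d+L^{d-2})=O(\delta L^d)$. Their sum over $i$ is $O(\delta^{1-d})$. It remains to multiply by $\delta^{d-2/3}$.
\end{proof}

\subsection{Curvature forces distortion}
Let $\Gamma$ be the group of isometries of $\R^d$ that preserve $\Lambda$, and $\Gamma_0$ the finite group of their linear parts. For $z\in\Z^d$ let $Q_z$ be the unit cube centered at $z$. For affine maps $\Phi,\Psi$ of $\R^d$ put
\[ \dist_z(\Phi,\Psi):=\min_{\gamma\in\Gamma}\ \sup_{Q_z}|\gamma\circ\Phi-\Psi|. \]
To an algebraic curvature tensor $\mathcal R$ associate the symmetric matrix $h(y)$ with
\[ h(y)a\cdot a=-\tfrac13\mathcal R(a,y,a,y). \]
This is the quadratic term of a metric in normal coordinates.

The next proposition says that local lattice charts for a curved metric cannot fit together well at all scales around a point.

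\begin{proposition}\label{rigidity}
There is $\eta>0$, depending only on $\Lambda$, with the following property. Let $R\ge1/\eta$ and $|\mathcal R|=1$. For $z\in\Z^d$, $|z|\le R$, let $\Phi_z$ be affine maps whose linear parts $F_z$ satisfy
\begin{equation}\label{metric}
|F_z^TF_z-I-R^{-3}h(z)|\le\eta R^{-3}|z|^2.
\end{equation}
Then for some $r\in[1,R]$,
\begin{equation}\label{heavy}
\sum_{|z|,|z'|\le r,\ |z-z'|=1}\dist_z(\Phi_{z'},\Phi_z)\ge\eta r^{d-1}.
\end{equation}
\end{proposition}

The proof is a blow-up argument of the kind used in regularity theory. Because of dislocations, the displacement from a fixed lattice is defined only modulo $\Lambda$, so we work with periodic functions of it. The fields \eqref{current} below combine the classical averaging of two isometric immersions \cite{Pog} with the idea of entropies for the eikonal equation \cite{DKMO}. Theorem \ref{serre} takes the place of the slicing used in Korn inequalities for functions with a small jump set \cite{CCF}.

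\begin{proof}[\textbf{Proof.}]
Assume there is a sequence of counterexamples with $\eta\to0$. We omit the index, pass to subsequences freely, and put $\epsilon:=\sqrt\eta$.

\textbf{(\textit{i}). Choice of scale.} Define
\[ E(r):=\inf_\Psi\ r^{-d}\sum_{|z|\le r}\dist_z(\Phi_z,\Psi), \]
where $\Psi$ runs over Euclidean isometries. By \eqref{metric}, $\Phi_0$ is an isometry. Taking $\Psi=\Phi_0$ and using the failure of \eqref{heavy}, we get $E(r)\le C_r\eta$ for each fixed $r$. Let $r$ now be the largest power of $2$ such that $(r/R)^3\le\epsilon$ and $E(r)\le\epsilon$. Since $R\ge\epsilon^{-2}$, we have $r\to\infty$; also $r/R\to0$. Put $\lambda:=(r/R)^3/\epsilon\le1$. By maximality,
\begin{equation}\label{alternative}
\lambda>1/8\qquad\text{or}\qquad E(2r)>\epsilon.
\end{equation}

Choose $\Psi$ for which the expression in $E(r)$ is at most $2\epsilon$. An orthogonal change of the variable $y$ only turns the grid and $\mathcal R$, so we may assume $\Psi(y)=y+b$. We may also assume $\lambda\to\lambda_\infty$ and $\mathcal R\to\mathcal R_\infty$, with corresponding matrix $h_\infty$.

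Compose each $\Phi_z$ with an element of $\Gamma$ so that, first, $|F_z-I|$ is minimal and, second, $|\Phi_z(z)-\Psi(z)|$ is minimal. On $Q_z$ put
\[ F:=F_z,\qquad s:=|F_z-I|,\qquad u:=\Phi_z-\Psi. \]
These functions are bounded, and $s+|u|\le C\dist_z(\Phi_z,\Psi)$ on $Q_z$. From now on we regard them as functions of $x=y/r\in B_5$. Then
\begin{equation}\label{core}
\int_{B_{3/4}}(s+|u|)\le C\epsilon.
\end{equation}

The jump of $s$ between adjacent cubes is at most $C\dist_z(\Phi_{z'},\Phi_z)$. Since \eqref{heavy} fails at radius $6r$, the total variation of $s$ on $B_5$ is at most $C\eta$. By the Poincar\'e inequality, $s$ is within $C\eta$ of a constant in $L^1(B_5)$, and by \eqref{core} this constant is at most $C\epsilon$. Fix $s_0>0$ with $s_0\sqrt d\le1/4$ and $|\gamma-I|>10s_0$ for all $\gamma\in\Gamma_0\setminus\{I\}$. We obtain
\begin{equation}\label{orientation}
\int_{B_5}s\le C\epsilon,\qquad|\{s>s_0/2\}|\le C\eta.
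\end{equation}

Let $\beta=\beta(s)\in[0,1]$ be a Lipschitz cutoff, equal to $1$ for $s\le s_0/2$ and to $0$ for $s\ge s_0$. Where $\beta\ne0$, the vector $u$ is at distance at least $1/4$ from $\Lambda\setminus\{0\}$. Write $\|t\|:=\dist(t,\Z)$ for real $t$. For every basis $k_1,\dots,k_d$ of $\Lambda^*$ we then have, with a constant depending on the basis,
\begin{equation}\label{basis}
\beta|u|\le C\beta\max_i\|k_i\cdot u\|.
\end{equation}

\textbf{(\textit{ii}). Almost conserved fields.} Fix $k\in\Lambda^*$ and a continuous, piecewise linear, $1$-periodic function $\sigma$. Only finitely many $k$ and $\sigma$ will be used. Put
\begin{equation}\label{current}
V_k:=\tfrac12(F^T+I)k,\qquad J:=\beta\,\sigma(k\cdot u)\,V_k.
\end{equation}

We claim that the jump of $J$ between adjacent cubes is at most $Cj$, where $j:=\dist_z(\Phi_{z'},\Phi_z)$. This is trivial if $j\ge c$, or if $\beta=0$ on both cubes. Otherwise, by the choice of $s_0$, the element $\gamma$ realizing $j$ is a translation. Then the jumps of $F$, and of $u$ modulo $\Lambda$, are at most $Cj$, and the claim follows. So the jump part of $\dv J$ has mass at most $C\eta$ in $B_5$. The same is true for $J\otimes V_k$.

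Inside a cube, $\nabla_x(k\cdot u)=r(F^Tk-k)$. We use $FF^T-I=F(F^TF-I)F^{-1}$ and \eqref{metric} to obtain
\begin{equation}\label{source}
\dv J=\frac r2\,\beta\,\sigma'(k\cdot u)\big(|F^Tk|^2-|k|^2\big)=\frac{\epsilon\lambda}2\,\beta\,\sigma'(k\cdot u)\big(h(x)k\cdot k+O(s)+o(1)\big).
\end{equation}
In particular, $\dv J$ and $\dv(J\otimes V_k)$ have mass at most $C\epsilon$ in $B_5$.

\textbf{(\textit{iii}). Propagation to a larger ball.} Take $\sigma=\|\cdot\|$ and put $U_k:=\beta\|k\cdot u\|$. We have $|J-U_kk|\le Cs$. By (\textit{ii}) and \eqref{orientation},
\begin{equation}\label{transport}
\Big|\int U_k\,k\cdot\nabla\zeta\Big|\le C\epsilon\|\zeta\|_{C^1},\qquad\zeta\in C^1_c(B_5).
\end{equation}
Every open cone contains a basis of $\Lambda^*$: complete a primitive vector in the cone to a basis, and add large multiples of it to the other vectors. So for $|x_0|\le4$ there are a basis $k_i$ and numbers $t_i$ with $x_0+t_ik_i\in B_{1/4}$.

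Take a bump function supported in $B(x_0,1/4)$ and slide it along the segment from $x_0$ to $x_0+t_ik_i$. By \eqref{transport} and \eqref{core}, the integral of $U_{k_i}$ over $B(x_0,1/8)$ is at most $C\epsilon$. Now use \eqref{basis}, \eqref{orientation} and a finite covering of $B_4$ to get
\begin{equation}\label{L1}
\int_{B_4}|u|\le C\epsilon.
\end{equation}

\textbf{(\textit{iv}). Higher integrability.} Fix a basis $k_i$ of $\Lambda^*$, and let $\mathcal K$ consist of the vectors $k_i$ and $k_i+k_j$, $i<j$. Let $\zeta\ge0$ be smooth, supported in $B_4$ and equal to $1$ on $B_3$. Put
\[ A:=\zeta\sum_{k\in\mathcal K}U_k\,V_k\otimes V_k. \]
By (\textit{ii}) and \eqref{L1}, $\|\dv A\|\le C\epsilon$.

At a given point let $i$ maximize $\|k_i\cdot u\|$. For each $j\ne i$, one of the vectors $k=k_j$, $k=k_i+k_j$ satisfies $\|k\cdot u\|\ge\frac12\|k_i\cdot u\|$. Together with $k_i$, these vectors form a basis. By \eqref{basis}, it follows that $\det A\ge c(\beta|u|)^d$ on $B_3$. Theorem \ref{serre} shows that
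\begin{equation}\label{higher}
v:=\beta u/\epsilon\quad\text{is bounded in }L^{d/(d-1)}(B_3).
\end{equation}

\textbf{(\textit{v}). The limit equation.} Fix $1<q<d/(d-1)$ and $k\in\mathcal K$. Now choose $\sigma$ with $\sigma(t)=t$ for $|t|\le1/4$. Then
\[ |\epsilon^{-1}J-(k\cdot v)k|\le C|v|\big(s+\mathbf 1_{\{|k\cdot u|>1/4\}}\big). \]
The last factor is bounded and tends to $0$ in measure. By \eqref{higher}, the left side tends to $0$ in $L^q(B_3)$.

By (\textit{ii}) and $\eta/\epsilon\to0$, the measures $\epsilon^{-1}\dv J$ converge in total variation on $B_3$ to $\frac12\lambda_\infty h_\infty k\cdot k$. Measures embed continuously in $W^{-1,q}$, and the matrices $k\otimes k$, $k\in\mathcal K$, span the symmetric matrices. Consequently,
\[ \sym\nabla v\to\tfrac12\lambda_\infty h_\infty\quad\text{in }W^{-1,q}(B_3). \]
We have $\Delta v=2\dv\sym\nabla v-\nabla\operatorname{tr}\sym\nabla v$. By the Calder\'on--Zygmund estimate, $v$ is therefore the sum of a sequence converging in $L^q(B_3)$ and a sequence of harmonic functions bounded in $L^q(B_3)$. Hence $v\to v_\infty$ in $L^1(B_{5/2})$, and
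\[ 2\sym\nabla v_\infty=\lambda_\infty h_\infty. \]

\textbf{(\textit{vi}). Conclusion.} For constant vectors $a,a'$, with directional derivatives $D_a,D_{a'}$, consider the Saint-Venant expression of a symmetric matrix field $T$:
\[ 2D_aD_{a'}(Ta\cdot a')-D_a^2(Ta'\cdot a')-D_{a'}^2(Ta\cdot a). \]
It vanishes if $T$ is a symmetrized gradient, and equals $2\mathcal R_\infty(a,a',a,a')$ if $T=h_\infty$. Since $|\mathcal R_\infty|=1$, some sectional curvature is nonzero. Thus $\lambda_\infty=0$, and $v_\infty(x)=Wx+w$ with $W$ skew-symmetric.

Consider the isometry $\Psi'(y):=\exp(\epsilon W/r)y+b+\epsilon w$. On $B_{5/2}$ we have $\Psi'-\Psi=\epsilon v_\infty+O(\epsilon^2)$. The supremum and the mean of the modulus of an affine map on a cube are comparable. Using \eqref{orientation} on the set where $\beta\ne1$, we get
\[ E(2r)\le C\epsilon\int_{B_{5/2}}|v-v_\infty|+O(\epsilon^2)+C\eta=o(\epsilon). \]
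So both alternatives in \eqref{alternative} eventually fail, a contradiction.
\end{proof}

\begin{lemma}\label{lower}
For any finite sets $X_\delta\subset M$ and any continuous $\psi\ge0$,
\[ \liminf_{\delta\to0}\ \delta^{-2/3}\int_M\psi\,e_{X_\delta,\delta}\ge c\int_M\psi|\Rm|^{1/3}. \]
\end{lemma}
\begin{proof}[\textbf{Proof.}]
Write $e:=e_{X_\delta,\delta}$. Fix $\tau>0$ and let $M_\tau:=\{|\Rm|\ge\tau\}$. Multiply all lengths by $1/\delta$, but keep $|\Rm|$ for the original curvature. For $p\in M_\tau$ put
\[ R:=(\delta^2|\Rm(p)|)^{-1/3},\qquad\mathcal R:=\Rm(p)/|\Rm(p)|. \]
In normal coordinates at $p$ the metric is $g(y)=I+R^{-3}h(y)+O(\delta^3|y|^3)$, and this expansion may be differentiated. Note that $R\to\infty$ and $\delta R\to0$ uniformly on $M_\tau$. So for small $\delta$ and $|y|\le2R$,
\[ |g(y)-I-R^{-3}h(y)|\le\eta R^{-3}|y|^2,\qquad|\nabla g(y)|\le CR^{-3}|y|. \]

For $|z|\le R$ choose $p_z\in\exp_pQ_z$ with $e(p_z)\le2\int_{\exp_pQ_z}e$. Let $I_z:T_{p_z}M\to\R^d$ be an isometry taking the copy $\Lambda'$ in the definition of $e(p_z)$ to $\Lambda$. If there is no such copy, let $I_z$ be any isometry. Put $\omega_z:=R^{-3}(1+|z|)$. By the geodesic equation, on $B(z,2r_0)$ the map $I_z\circ\exp_{p_z}^{-1}\circ\exp_p$ is within $C\omega_z$ of an affine map $\Phi_z$ with $F_z^TF_z=g(z)$. These maps satisfy \eqref{metric}. We claim that for $|z-z'|=1$,
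\begin{equation}\label{overlap}
\dist_z(\Phi_{z'},\Phi_z)\le Ct,\qquad t:=e(p_z)+e(p_{z'})+\omega_z.
\end{equation}

The left side is bounded, so we may assume $t$ is small. Both charts then describe the same points of $X_\delta$. Hence $T:=\Phi_z\circ\Phi_{z'}^{-1}$ maps each point of $\Lambda\cap B(\Phi_{z'}(z'),r_0/2)$ to within $Ct$ of $\Lambda$. This ball contains an affine basis of $\Lambda$. So on it $T$ is within $Ct$ of an affine map $\gamma$ with $\gamma\Lambda\subset\Lambda$. The linear part of $\gamma$ is nearly orthogonal, and the inner products in $\Lambda$ form a discrete set. Therefore $\gamma\in\Gamma$, which proves \eqref{overlap}.

For $1\le r\le R$ we have $\sum_{|z|\le r}\omega_z\le CR^{-1}r^{d-1}$, which is negligible in \eqref{heavy}. By Proposition \ref{rigidity}, every $p\in M_\tau$ is thus the center of a ball $B_p:=B(p,r+d)$, with $1\le r\le R$, such that
\[ \int_{B_p}e\ge cr^{d-1}\ge\frac{cr^d}R\ge c\,\delta^{2/3}|\Rm(p)|^{1/3}\vol(5B_p). \]
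By Vitali's covering lemma, there are disjoint balls $B_p$ whose enlargements $5B_p$ cover $M_\tau$. In the original metric their radii tend to $0$ uniformly, and so do the oscillations of $\psi$ and $|\Rm|^{1/3}$ on them. Multiply by $\inf_{B_p}\psi$, sum, and return to the original metric:
\[ \delta^{-2/3}\int_M\psi e\ge c\int_{M_\tau}\psi|\Rm|^{1/3}-o(1). \]
Now let $\delta\to0$ and then $\tau\to0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[\textbf{Proof of Theorems \ref{thm_main} and \ref{thm_local}.}]
Let $Y_\delta$ be the sets from Lemma \ref{construction}. Since $\#Y_\delta=O(\delta^{-d})$, Lemma \ref{exchange} gives
\[ \int\psi\dd\mu_\delta\le\int\psi\dd\mu_{Y_\delta,\delta}+O(\delta^{1/3}). \]
As $\tau$ is arbitrary, this proves the upper estimate for every $d\ge2$. In particular, $\mu_\delta(M)$ is bounded above.

For the lower estimate apply Lemmas \ref{curved} and \ref{lower} to $\psi+\tau$, subtract $\tau\mu_\delta(M)$, and let $\tau\to0$. The choice $\psi\equiv1$ gives Theorem \ref{thm_main}.

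Finally, suppose that the isometry group is transitive. Apply Lemma \ref{exchange} with $Y$ an isometric image of $X_\delta$, and average over the group. Doing this for $\psi$ and for $\max\psi-\psi$, we find that the mean of $\psi$ over $X_\delta$ differs from its mean over $M$ by at most $\ell\delta$. By \eqref{mu}, this implies \eqref{uniform}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor_tammes}.}]
Put $a:=\rho_d\vol(M)$ and $\delta_N:=\delta_N(M)$. We have $N(M,\delta_N)\ge N$, and $N(M,\delta)<N$ for $\delta>\delta_N$. For large $N$, Theorem \ref{thm_main} therefore gives
\[ a\delta_N^{-d}\big(1-C_M\delta_N^{2/3}\big)\le N\le a\delta_N^{-d}\big(1-c_M\delta_N^{2/3}\big). \]
Taking $d$-th roots shows that $(a/N)^{1/d}-\delta_N$ is comparable to $\delta_N^{5/3}$, and hence to $N^{-5/(3d)}$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor_cryst}.}]
Take $\psi\equiv1$. The lower bound is Lemma \ref{lower}. The upper bound follows from Lemma \ref{curved} and Theorem \ref{thm_main}.
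\end{proof}

\end{document}
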